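\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Wb}{\overline W}
\newcommand{\GPE}{\mathrm{GPE}_\times}

\begin{document}
\title{Approximating the Permanent of a Random Matrix\\ with Mean $\sqrt{\ln n/n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How small can the mean of a random matrix be before its permanent becomes hard to approximate? Eldar and Mehraban gave a quasi-polynomial time algorithm for mean $1/\mathrm{poly}(\ln\ln n)$. The best previous result, due to Koehler and Leung, reaches mean $n^{-1/3+\eps}$ for complex Gaussian entries.

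We give a deterministic polynomial-time algorithm that approximates the permanent of a typical $n\times n$ matrix with unit variance and mean $|\mu|\ge C\sqrt{\ln n/n}$ to inverse polynomial relative error. The entries need only be independent, with a bounded moment of some order larger than four. For complex Gaussian entries any $C>1$ works, and the result is tight in two senses:
\begin{enumerate}
\item \textbf{Roots:} if $J$ is the all-ones matrix and $W$ is standard complex Gaussian, the largest root of $\mu\mapsto\Per(\mu J+W)$ has modulus $(1+o(1))\sqrt{\ln n/n}$.
\item \textbf{Hardness:} for $|\mu|\le n^{-1/2}$ the problem is as hard as the zero-mean problem that underlies BosonSampling.
\end{enumerate}
The main new step is a contraction argument for the matching polynomial, in a norm that averages over all of its vertex-deleted versions at once.
\end{abstract}

\section{Introduction}

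\subsection{Average-case complexity of the permanent}

The permanent $\Per(A)=\sum_{\sigma\in S_n}\prod_iA_{i,\sigma(i)}$ is $\#P$-hard to compute \cite{Val}, although it can be approximated efficiently when the entries are non-negative \cite{JSV}. Aaronson and Arkhipov \cite{AA} conjectured that approximation is $\#P$-hard on average for complex Gaussian matrices of mean zero. Their case for the hardness of BosonSampling rests on this conjecture.

Eldar and Mehraban \cite{EM} tested the conjecture by giving the entries a small mean $\mu$. They showed that $\mu=1/\mathrm{poly}(\ln\ln n)$ already allows a quasi-polynomial time algorithm. This leaves the question of where between that value and zero the problem becomes hard.

\subsection{The interpolation method}

Write $A=\mu J+W$, where $W$ has mean zero, and put
\[
g(z)=\Per(J+zW)/n!,\qquad\text{so that}\qquad \Per(A)=\mu^n\,n!\,g(1/\mu).
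\]
Barvinok's method \cite{Bar} approximates $\ln g$ by a Taylor polynomial. It needs a region that is free of roots of $g$.

The algorithm of \cite{EM} bounds the number of roots by Jensen's formula and follows a curve that avoids them. Ji, Jin and Lu \cite{JJL} reached $\mu=1/\mathrm{poly}(\ln n)$ by truncating $g$ itself. Koehler and Leung \cite{KLa} combined Jensen's formula with a reweighted second moment, a method also used for spin glasses in \cite{BHL}. They obtained a root-free disk of radius $\tilde\Omega(n^{1/3})$ for complex Gaussian entries, and hence a polynomial-time algorithm for $|\mu|\ge n^{-1/3+\eps}$. For i.i.d.\ subexponential entries they reached radius about $n^{1/4}$. They also showed that most Gaussian roots have modulus $\Theta(\sqrt n)$.

\subsection{Main results}

\begin{theorem*}[Informal statement of Theorem \ref{thm:main}]
Let $W$ have independent entries with mean $0$, variance at most $1$, and bounded $q$-th moment for some $q>4$. If $|\mu|\ge C\sqrt{\ln n/n}$, a deterministic polynomial-time algorithm approximates $\Per(\mu J+W)$ to inverse polynomial relative error with probability $1-o(1)$. For sub-Gaussian entries and $|\mu|=\Omega(\sqrt{\ln n/n})$, it is enough that $|\mu|$ exceed the modulus of every row and column average of $W$ by a factor $1+\eps$.
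\end{theorem*}

Theorem \ref{thm:main} also gives a polynomially small mean for every $q>2$. Two further results show how little room is left.

\begin{theorem}[The largest root]\label{thm:root}
Let $W$ be a standard complex Gaussian matrix. The largest modulus of a root of $\mu\mapsto\Per(\mu J+W)$, divided by $\sqrt{\ln n/n}$, tends to $1$ in probability.
\end{theorem}

Let $\GPE^\mu$ be the following problem \cite{AA,EM}. Given $\eps$, $\delta$ and a complex Gaussian matrix with mean $\mu$ and variance $1$, estimate its permanent to relative error $\eps$ with probability $1-\delta$, in time $\mathrm{poly}(n,1/\eps,1/\delta)$.

\begin{theorem}[Hardness]\label{thm:hard}
If $|\mu|\le n^{-1/2}$, then $\GPE^0$ reduces to $\GPE^\mu$ in polynomial time.
\end{theorem}

Theorem \ref{thm:hard} sharpens reductions in \cite{EM,KLa} and uses the anticoncentration theorem of \cite{KLb}. If the conjecture of \cite{AA} holds, the transition from hard to easy therefore occurs at $\mu=n^{-1/2+o(1)}$.

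\subsection{Locating the roots}

As in \cite{KLa}, we compare $g$ with the matching polynomial $m$ of the complete bipartite graph with edge weights $zW_{uv}/n$. The Heilmann--Lieb recurrence \cite{HL} expresses the effect of deleting a vertex $v$ as a random linear combination of polynomials that do not depend on the edges at $v$. Each such combination is small with high probability. However, the recurrence visits $4^n$ subgraphs, which is too many for a union bound.

We collect all of these subgraphs into one vector and bound its norm. This needs only one probabilistic estimate per vertex. Contraction of a hierarchy of linear equations is the classical Kirkwood--Salsburg method \cite{Rue}. Here the usual supremum norm is replaced by an average, which is able to see the random cancellation. A saddle point argument then transfers the result from $m$ to $g$.

\subsection{From roots to a polynomial-time algorithm}

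Near the edge of the root-free disk we need $\Theta(\ln n)$ Taylor coefficients of $\ln m$. Direct computation would take quasi-polynomial time. We write the coefficients as sums over Godsil's tree-like walks \cite{God}, discard the walks with many cycles, and evaluate the rest by color coding \cite{AYZ}. Harbuzova, Lepsveridze, Majid and Moitra \cite{HLMM} used the same plan of truncation, color coding and derandomization by conditional expectations for the Sherrington--Kirkpatrick model. Their expansion is different from the one needed here.

\subsection{Discussion and open problems}

The complexity of the range $n^{-1/2}<|\mu|<\sqrt{\ln n/n}$ remains open. Theorem \ref{thm:root} shows that the Taylor series of $\ln g$ diverges once $|\mu|\le(1-\eps)\sqrt{\ln n/n}$, but it does not exclude other algorithms. Our results also assume a moment of order larger than two, whereas the theorem of \cite{EM} is stated for finite variance. Finally, we have not tried to optimize the exponent of the running time.

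\section{Preliminaries}

\subsection{Notation}

Throughout, $n$ is large and
\[
\ell=\ln n,\qquad N=2n,\qquad r=\sqrt n\,\ell^{-1/3},\qquad K=\lceil n\ell^{-1/2}\rceil .
\]
Thus $n/\ell\ll r^2\ll K\ll n$. We fix $\gamma\ge1$, and \emph{w.h.p.} means with probability $1-O(n^{-\gamma})$. Constants may depend on $\gamma$ and on other parameters declared fixed. Running times count arithmetic operations and comparisons. The symbol $\avg$ denotes a uniform average.

\begin{definition}[Noise matrix]
A \emph{noise matrix} is an $n\times n$ matrix $W$ whose entries are independent complex random variables with mean $0$ and variance at most $1$. They need not be identically distributed. It is \emph{$M$-bounded}, for $M\ge1$, if all $|W_{ij}|\le M$. It is \emph{sub-Gaussian} if all $\E e^{|W_{ij}|^2/B}\le2$ for a fixed $B$.
\end{definition}

Let $V$ be the set of all $N$ rows and columns. For a row $u$ and a column $v$, write $W_{uv}=W_{vu}$ for their entry. Put $W_{uv}=0$ if $u$ and $v$ are on the same side. Let
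\[
\Wb_v=\frac1n\sum_uW_{uv},\qquad h(W)=\max_{v\in V}|\Wb_v| .
\]
For $S\subseteq V$ define
\[
m_S(z)=\sum_{\mathcal M}\ \prod_{uv\in\mathcal M}\frac{zW_{uv}}n ,
\]
where $\mathcal M$ ranges over the matchings that avoid $S$. Put $m=m_\emptyset$ and $S+v=S\cup\{v\}$. Splitting according to the partner of $v\notin S$ gives
\begin{equation}\label{eq:rec}
m_S=m_{S+v}+\frac zn\sum_{u\notin S+v}W_{uv}\,m_{S+u+v}.
\end{equation}
A matching with $k$ edges extends to $(n-k)!$ permutations. Hence the coefficients of $g$ are
\begin{equation}\label{eq:bk}
g_k=b_k\,[z^k]m,\qquad b_k=n^k(n-k)!/n!\ge1 .
\end{equation}

\subsection{Basic estimates}

We use the following standard facts \cite[Chapters 2, 4, 6]{Ver}. Here $p\ge2$, and the $X_u$ are independent and centered.
\begin{itemize}
\item[(F1)] If $|X_u|\le b$, then $(\E|\sum X_u|^p)^{1/p}\le C\sqrt p\,(\sum\E|X_u|^2)^{1/2}+Cpb$.
\item[(F2)] Let the $X_u$ be sub-Gaussian, and let $a_u,a_{uu'}$ be vectors in a space with a Euclidean seminorm. Except with probability $2e^{-p}$,
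\[
\Big\|\sum_uX_ua_u\Big\|^2\le Cp\sum_u\|a_u\|^2,\qquad
\Big\|\sum_{u\ne u'}X_uX_{u'}a_{uu'}\Big\|^2\le Cp^2\sum_{u\neq u'}\|a_{uu'}\|^2 .
\]
(Apply the scalar Khintchine inequality, after decoupling in the second case, and then the inequalities of Minkowski and Markov.)
\item[(F3)] If $W$ is sub-Gaussian, then w.h.p.\ $\|W\|_{\rm op}\le C\sqrt n$ and $\max|W_{ij}|\le C\sqrt\ell$.
\end{itemize}

The next lemma is essentially the second moment bound of \cite{EM}.

\begin{lemma}[Growth]\label{lem:growth}
For any noise matrix, w.h.p.\ $\sum_k|g_k|r^k\le e^{2r^2}$. On this event $|m(z)|\le e^{2r^2}$ for $|z|\le r$.
\end{lemma}
\begin{proof}
Distinct matchings give orthogonal monomials, so $\E|g_k|^2\le b_k^2n^{-2k}\binom nk^2k!=1/k!$. By Cauchy--Schwarz, $(\sum|g_k|r^k)^2\le2\sum(2r^2)^k|g_k|^2$. The right side has mean at most $2e^{2r^2}$. Apply Markov's inequality and \eqref{eq:bk}.
\end{proof}

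\begin{lemma}[From a net to a disk]\label{lem:net}
Let $F$ be a polynomial map from a disk to a seminormed space, with $\|F'\|\le\Lambda\|F\|$ on the disk. Let $f$ be a linear functional of norm at most $1$. If $|f(F(z_0))|\ge\frac12\|F(z_0)\|>0$, then $f(F(z))\ne0$ for every $z$ in the disk with $|z-z_0|\le1/(4\Lambda)$.
\end{lemma}
\begin{proof}
By Gr\"onwall's inequality, $\|F(z)-F(z_0)\|\le(e^{1/4}-1)\|F(z_0)\|<\frac12\|F(z_0)\|$.
\end{proof}

\begin{lemma}[Truncation]\label{lem:trunc}
Let $W$ be a noise matrix with all $\E|W_{ij}|^q\le B$, where $q>2$. Let $M\ge1$ and $\delta=BM^{-q}\le1$. Then $W$ can be coupled with an $M$-bounded noise matrix so that the two agree with probability at least $1-2n^2\delta$.
\end{lemma}
\begin{proof}
For an entry $X$ let $a=\E[X1_{|X|>M}]$. Then $|a|\le\delta M$ and $|a|^2\le\delta\,\E[|X|^21_{|X|>M}]$. Using an independent coin, replace $X$ by $X1_{|X|\le M}$ with probability $1-\delta$ and by $(1-\delta)a/\delta$ otherwise. The new entry has mean $0$, variance at most $1$ and modulus at most $M$. It differs from $X$ with probability at most $2\delta$.
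\end{proof}

\section{Roots of the interpolating polynomial}

\subsection{Bounded entries}

\begin{proposition}\label{prop:bdd}
There is a constant $c>0$ such that for every $M$-bounded noise matrix, w.h.p.\ $m$ has no root with
\[
|z|\le R:=c\min\{\sqrt{n/\ell},\ n/(M\ell)\}.
\]
\end{proposition}

\begin{proof}
Let $p=(\gamma+6)\ell$ and $\kappa=4^{-p}$. For a vector $F=(F_S)_{S\subseteq V}$ define
\[
\|F\|^p=\sum_S|S|!\,(\kappa/N)^{|S|}\,|F_S|^p .
\]
Let $(D_vF)_S=F_{S+v}$ if $v\notin S$, and $(D_vF)_S=0$ otherwise. A nonempty set $T$ can be written as $S+v$ in $|T|$ ways, so
\begin{equation}\label{eq:shift}
\kappa\avg_v\|D_vF\|^p=\|F\|^p-|F_\emptyset|^p .
\end{equation}
Fix $|z|\le R$ and take $F_S=m_S(z)$. This vector is nonzero because $m_V=1$. Put
\[
X_v=\frac1n\sum_uW_{uv}D_uD_vF .
\]
By \eqref{eq:rec}, $D_vF+zX_v$ agrees with $F$ on sets that avoid $v$, and vanishes on the others. Hence
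\begin{equation}\label{eq:tri}
\|D_vF\|\le\|F\|+|z|\,\|X_v\| .
\end{equation}

The vectors $D_vF$ and $D_uD_vF$ do not depend on the entries at $v$. Let $\E_v$ denote expectation over those entries. For scalars $a_u$ and $\bar a=(\avg|a_u|^p)^{1/p}$, we have $\sum|a_u|^2\le N\bar a^2$ and $\max|a_u|\le N^{1/p}\bar a\le e\bar a$. Applying (F1) to each coordinate, and then \eqref{eq:shift} to $D_vF$, gives
\[
\E_v\|X_v\|^p\le\Gamma^p\avg_u\|D_uD_vF\|^p\le(4\Gamma)^p\|D_vF\|^p,\qquad \Gamma=C\big(\sqrt{p/n}+pM/n\big).
\]
So $\|X_v\|\le4e\Gamma\|D_vF\|$ except with probability $e^{-p}$. Choose $c\le 1$ so that $4e\Gamma R\le\frac12$. If the bound holds for every $v$, then \eqref{eq:tri} gives $\|D_vF\|\le2\|F\|$ for every $v$. By \eqref{eq:shift}, $\|F\|^p-|m(z)|^p\le2^{-p}\|F\|^p$. Therefore
\begin{equation}\label{eq:half}
|m(z)|\ge\tfrac12\|F\|>0 .
\end{equation}

It remains to treat all $z$ at once. We have $F'=\frac1{2n}\sum_{u,v}W_{uv}D_uD_vF$. Two applications of \eqref{eq:shift} give $\avg_{u,v}\|D_uD_vF\|\le16\|F\|$, so $\|F'\|\le32Mn\|F\|$ everywhere. Since $RM\le n$, the disk has a net of mesh $1/(128Mn)$ with $O(n^4)$ points. With probability $1-O(n^5e^{-p})$, \eqref{eq:half} holds at all of them. Lemma \ref{lem:net} completes the proof.
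\end{proof}

\subsection{Sub-Gaussian entries: the sharp radius}

\begin{proposition}\label{prop:sharp}
Fix $\eps\in(0,1)$, let $W$ be a sub-Gaussian noise matrix, and put $R=\eps^{-1}\sqrt{n/\ell}$. W.h.p.\ every root $z$ of $m$ with $|z|\le R$ satisfies $|1+z\Wb_v|<\eps$ for some $v\in V$.
\end{proposition}

The previous proof loses a constant factor because it treats the whole sum in \eqref{eq:rec} as an error. We now separate the average $\Wb_v$ from that sum. Introduce a variable $x_u$ for each vertex, and let
\[
P(x)=\sum_{\mathcal M}\ \prod_{uv\in\mathcal M}\frac{zW_{uv}}n\prod_{u\text{ unmatched}}x_u,\qquad P_v=\partial_vP,\qquad\nabla_u=\partial_u-1,
\]
where $\partial_u=\partial/\partial x_u$. Then $P(\one)=m(z)$. The polynomial $P_v$ involves neither $x_v$ nor the entries at $v$.

Put $t=R/\sqrt n$ and $\lambda=\ell^{1/8}$. For a polynomial $f(x)$ define the Euclidean seminorms
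\[
|f|_k^2=\avg_{(u_1,\dots,u_k)\in V^k}\big|(\nabla_{u_1}\cdots\nabla_{u_k}f)(\one)\big|^2,\qquad
\|f\|^2=\sum_{k=0}^K\lambda^k|f|_k^2,\qquad
\|f\|_+^2=\sum_{k=0}^{K+2}\lambda^k|f|_k^2 .
\]
Since $\avg_u|\nabla_uf|_k^2=|f|_{k+1}^2$, we have
\begin{gather}
\|f\|^2\le|f(\one)|^2+\lambda\avg_u\|\nabla_uf\|^2,\label{eq:up}\\
\avg_u\|\nabla_uf\|^2\le\lambda^{-1}\|f\|_+^2,\qquad
\avg_{u,u'}\|\nabla_u\nabla_{u'}f\|^2\le\lambda^{-2}\|f\|_+^2 .\label{eq:down}
\end{gather}
We will also use the identities
\begin{equation}\label{eq:pow}
\nabla_u^\nu1=(-1)^\nu,\qquad\nabla_u^\nu x_u=(-1)^\nu(x_u-\nu).
\end{equation}
We first show that cutting the sum off at level $K$ is harmless.

\begin{lemma}\label{lem:cut}
W.h.p., for all $|z|\le R$ and all $v$,
\[
\|P\|>0,\qquad\|P\|_+\le2\|P\|,\qquad\|P_v\|_+\le\|P_v\|+\|P\| .
\]
\end{lemma}

\begin{proof}
\emph{A lower bound on $\|P\|$.} Applying $1+s\nabla_u$ and setting $x_u=1$ sends $x_u$ to $1$, and sends $1$ to $1-s$. Hence
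\[
\Big(\prod_u(1+s\nabla_u)P\Big)(\one)=m\big((1-s)^2z\big)=:\sum_ka_ks^k .
\]
The left side shows that $|a_k|\le N^k|P|_k/k!$. Setting $s=1$ gives $\sum a_k=1$. Since $9R\le r$, Lemma \ref{lem:growth} and Cauchy's estimate on $|s|=2$ give $|a_k|\le2^{-k}e^{2r^2}$. So the terms beyond $k_0=\lceil4r^2\rceil\le K$ contribute at most $\frac12$ to $\sum a_k$, and
\[
\tfrac12\le\|P\|\sum_{k\le k_0}N^k/k!\le\|P\|\,(eN/k_0)^{k_0}.
\]
As $k_0\ln(eN/k_0)=o(K)$, we get $\|P\|\ge e^{-K/2}$.

\emph{An upper bound on the top levels.} Let $K<k\le K+3$. Suppose that the word $(u_1,\dots,u_k)$ contains each $u$ exactly $\nu_u$ times. By \eqref{eq:pow}, applying it to $P$ and evaluating at $\one$ multiplies the weight of a matching by $\pm\prod_{u\text{ unmatched}}(1-\nu_u)$. We have
\[
\sum_{\nu\ge0}(1-\nu)^2y^\nu/\nu!=e^y(1-y+y^2)\le e^{y^2}.
\]
For a matching with $j$ edges, the average over words of the squared factor is therefore
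\[
\frac{k!}{N^k}\,[y^k]\ e^{2jy}\big(e^y(1-y+y^2)\big)^{N-2j}\le e^{2j}(e^2k/N)^{k/2}.
\]
Here we bounded the coefficient by evaluating the series at $y=\sqrt{k/N}\le1$. Write $P=\sum_jz^jP^{[j]}$. By orthogonality of matchings, $\E|P^{[j]}|_k^2\le e^{2j}(e^2k/N)^{k/2}/j!$. Cauchy--Schwarz, as in Lemma \ref{lem:growth}, gives
\[
\E\sup_{|z|\le R}\lambda^k|P|_k^2\le2e^{2e^2R^2}(e^2\lambda^2k/N)^{k/2}\le e^{-3K},
\]
because $R^2=o(K)$ and $\lambda^2K/N\to0$. So w.h.p.\ $\lambda^k|P|_k^2\le e^{-2K}$ for these three values of $k$ and all $|z|\le R$.

Finally, $P_v=P+\nabla_vP$ gives $|P_v|_k\le|P|_k+\sqrt N|P|_{k+1}$. Thus levels $K+1$ and $K+2$ of both $P$ and $P_v$ are negligible compared with $\|P\|\ge e^{-K/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Work on the events of (F3) and Lemma \ref{lem:cut}. Put $y_v=x_v-1$ and $U_v=\frac zn\sum_uW_{uv}\nabla_u$. The recurrence $P=x_vP_v+\frac zn\sum_uW_{uv}\partial_uP_v$ becomes
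\begin{equation}\label{eq:key}
P=(1+z\Wb_v)P_v+U_vP_v+y_vP_v .
\end{equation}

\emph{Step 1: the error terms.} Suppose that $f$ does not involve $x_v$, so that $\nabla_vf=-f$. By \eqref{eq:pow}, a word with $\nu$ copies of $v$, evaluated at $\one$, gives $\nu$ times as much in modulus on $y_vf$ as on $f$. Writing $\nu^2=\nu+\nu(\nu-1)$, we get
\[
|y_vf|_k^2=\frac kN|f|_{k-1}^2+\frac{k(k-1)}{N^2}|f|_{k-2}^2 .
\]
Hence
\begin{equation}\label{eq:y}
\|y_vf\|\le\sqrt{2\lambda K/N}\,\|f\|\le\lambda^{-1}\|f\| .
\end{equation}

Take a net of the disk $|z|\le R$ with mesh $1/(4n^2)$ and $O(n^5)$ points. We claim that w.h.p., for all net points and all $v$,
\begin{equation}\label{eq:U}
\|U_vP_v\|\le C\lambda^{-1/2}\|P_v\|_+,\qquad\|U_v^2P_v\|\le C\lambda^{-1}\|P_v\|_+ .
\end{equation}
Condition on the entries away from $v$, and use (F2) with $p=(\gamma+7)\ell$, together with \eqref{eq:down} and $t\sqrt\ell=O(1)$. This proves the first bound. It also proves the second for the terms of $U_v^2$ with $u\ne u'$.

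For the diagonal terms, note that $\nabla_u^2=-1-2\nabla_u$ on multi-affine polynomials. So $\avg_u\|\nabla_u^2P_v\|^2\le C\|P_v\|_+^2$. By (F3), $\sum_u|W_{uv}|^4\le Cn\ell$. By Cauchy--Schwarz, the diagonal terms contribute at most $Ct^2\sqrt\ell\,\|P_v\|_+$, which is at most $\lambda^{-1}\|P_v\|_+$. This proves \eqref{eq:U}.

\emph{Step 2: contraction.} Let $z$ be a net point with $|1+z\Wb_v|\ge\eps/2$ for all $v$. By \eqref{eq:key}, \eqref{eq:y}, \eqref{eq:U} and Lemma \ref{lem:cut},
\[
\tfrac\eps2\|P_v\|\le\|P\|+C\lambda^{-1/2}(\|P_v\|+\|P\|).
\]
Since $\lambda\to\infty$, it follows that $\|P_v\|_+\le C\|P\|$.

Next apply $U_v$ to \eqref{eq:key}. It commutes with multiplication by $y_v$, because $W_{vv}=0$. We obtain
\[
(1+z\Wb_v)\,U_vP_v=U_vP-U_v^2P_v-y_vU_vP_v ,
\]
and therefore $\|U_vP_v\|\le C\|U_vP\|+C\lambda^{-1}\|P\|$. By \eqref{eq:key} again, $\nabla_vP=P_v-P=-z\Wb_vP_v-U_vP_v-y_vP_v$. So
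\[
\|\nabla_vP\|\le C\|U_vP\|+C\big(|z\Wb_v|+\lambda^{-1}\big)\|P\| .
\]
The operator norm bound in (F3) gives
\[
\avg_v|z\Wb_v|^2\le Ct^2,\qquad\avg_v\|U_vP\|^2\le Ct^2\avg_u\|\nabla_uP\|^2\le Ct^2\|P\|^2 .
\]
As $t\le\lambda^{-1}$, we conclude that $\avg_v\|\nabla_vP\|^2\le C\lambda^{-2}\|P\|^2$. By \eqref{eq:up}, $\|P\|^2\le|m(z)|^2+C\lambda^{-1}\|P\|^2$. Hence $|m(z)|\ge\frac12\|P\|>0$.

\emph{Step 3: all $z$.} We have $\partial_zP=\frac1{2n}\sum_{u,v}W_{uv}(1+\nabla_u)(1+\nabla_v)P$. By \eqref{eq:down}, (F3) and Lemma \ref{lem:cut}, $\|\partial_zP\|\le n^2\|P\|$ on the whole disk. If $|1+z\Wb_v|\ge\eps$ for all $v$, then Step 2 applies to the net point nearest to $z$. Lemma \ref{lem:net} gives $m(z)\neq0$.
\end{proof}

\subsection{From matchings to the permanent}

For a power series $\Phi$ with $\Phi(0)=0$, define
\[
\I[\Phi](z)=\sum_{k=0}^Kb_kz^k\,[z^k]e^{\Phi}.
\]
By \eqref{eq:bk}, $\I[\ln m]$ is the truncation of $g$ at degree $K$. The following lemma is proved in Appendix \ref{app:saddle}.

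\begin{lemma}\label{lem:saddle}
Fix $\theta\in(0,1)$ and $C_0$. Let $\Phi,\hat\Phi$ be analytic on $|z|\le R$ and vanish at $0$. Suppose that $|\Phi|\le C_0r^2$ and $|\Phi-\hat\Phi|\le\delta\le1$ on this disk. Then for large $n$, uniformly in $R$ and $|z|\le\theta R$,
\[
|\I[\Phi](z)|\ge e^{-O(r^2)},\qquad\big|\I[\hat\Phi](z)/\I[\Phi](z)-1\big|\le C\delta+e^{-\Omega(K)} .
\]
\end{lemma}

\begin{corollary}\label{cor:transfer}
Fix $\theta\in(0,1)$. Suppose that the event of Lemma \ref{lem:growth} holds, and that $m$ has no root with $|z|\le R_0$, where $R_0\le r/2$. Write $\ln m=\sum_{k\ge1}c_kz^k$. Then:
\begin{enumerate}
\item $|c_k|\le4r^2R_0^{-k}$ for all $k$.
\item $g$ has no root with $|z|\le\theta^2R_0$.
\item If $\hat\Phi$ is a polynomial with $\hat\Phi(0)=0$ and $|\hat\Phi-\ln m|\le\delta\le1$ on $|z|\le\theta R_0$, then $|\I[\hat\Phi]/g-1|\le C\delta+e^{-\Omega(K)}$ on $|z|\le\theta^2R_0$.
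\end{enumerate}
\end{corollary}
\begin{proof}
We have $\operatorname{Re}\ln m\le2r^2$ on $|z|\le R_0$, so the first item is Carath\'eodory's coefficient inequality. It gives $|\ln m|=O(r^2)$ on $|z|\le\theta R_0$. Apply Lemma \ref{lem:saddle} with $R=\theta R_0$. By Lemma \ref{lem:growth}, $|g-\I[\ln m]|\le2^{-K}e^{2r^2}$ on $|z|\le r/2$. This is $e^{-\Omega(K)}$ times the lower bound $e^{-O(r^2)}$, because $r^2=o(K)$.
\end{proof}

\section{Computing the Taylor coefficients}

\begin{proposition}\label{prop:coef}
Fix $C_0$. Let $W$ be an $M$-bounded noise matrix, and let
\[
L\le C_0\ell,\qquad R\le C_0\min\{\sqrt{n/\ell},\ n/(M\ell)\}.
\]
A deterministic polynomial-time algorithm computes numbers $\hat c_1,\dots,\hat c_L$ such that w.h.p.
\[
\sum_{k\le L}|\hat c_k-c_k|R^k\le n^{-\gamma},
\]
where the $c_k$ are the Taylor coefficients of $\ln m$.
\end{proposition}

\subsection{Tree walks}

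A \emph{walk of length $k$} is a rooted plane tree with $k$ edges, together with a map $\phi$ from its nodes to $V$ that sends adjacent nodes to distinct vertices. It is \emph{proper} if the root goes to a row, adjacent nodes go to opposite sides, and $\phi$ is injective on every path from the root. Let $W(\phi)$ be the product of the entries along its $k$ edges.

As formal power series, $zm'/m=\sum_{v\text{ row}}(1-m_{\{v\}}/m)$. By \eqref{eq:rec},
\[
\frac{m_{S+v}}{m_S}=\sum_{j\ge0}\Big(-\frac zn\sum_{u\notin S+v}W_{uv}\frac{m_{S+v+u}}{m_{S+v}}\Big)^j .
\]
Iterating gives the expansion of \cite{God}:
\begin{equation}\label{eq:walk}
c_k=-\frac{(-1/n)^k}{k}\sum_{\phi\text{ proper, of length }k}W(\phi).
\end{equation}

The image of a walk is a connected multigraph, whose vertex set we call $V_\phi$. Its \emph{rank} is the number of distinct edges minus $|V_\phi|-1$.

Consider two walks $\phi,\phi'$ of length $k$ that together use $d$ distinct edges. Put $\beta(\phi,\phi')=M^{2k-2d}$ if each of these edges is used at least twice in total, and $\beta(\phi,\phi')=0$ otherwise. Then $|\E\,W(\phi)\overline{W(\phi')}|\le\beta(\phi,\phi')$. Moreover, $\beta$ is invariant under all permutations of $V$.

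\begin{lemma}\label{lem:count}
There is $C_1$, depending only on $C_0$, such that for all $k\le L$ and $s\ge0$,
\[
\Sigma_s:=(R/n)^{2k}\sum_{\phi,\phi':\ \operatorname{rank}\phi\ge s}\beta(\phi,\phi')\le n^{C_1-s/2}.
\]
\end{lemma}
\begin{proof}
Take a pair with $\beta\neq0$ that uses $d$ distinct edges and $j$ vertices. Then $d\le k$. The union of the two images has at most two components and at least $s$ independent cycles, so $j\le d+2-s$.

The two trees have $\tau=2k+2\le N$ nodes in total. To specify the pair, choose the trees, the nodes at which a vertex first appears, those $j$ vertices, and an earlier node with the same image for each remaining node. The number of choices is at most
\[
16^k\,2^\tau N^j\tau^{\tau-j}\le4\cdot64^kN^{d+2-s}\tau^{2k-d+s}.
\]
So each of the $O(k^2)$ pairs $(d,j)$ contributes at most
\[
4\cdot64^kN^2\,(\tau/N)^s\,(R^2N\tau/n^2)^d\,(RM\tau/n)^{2k-2d}
\]
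to $\Sigma_s$. The bases of the last two powers are $O(1)$. Also $k\le C_0\ell$ and $\tau/N\le n^{-1/2}$. The lemma follows.
\end{proof}

\subsection{Color coding}

For a coloring $\chi:V\to[j]$ and a set $S$ of size $j$, let
\[
\eta_\chi(S)=\frac{j^j}{j!}\,1[\chi\text{ is injective on }S]-1 .
\]
Because the input is random, we need the colorings to be balanced only on average over $S$.

\begin{lemma}\label{lem:color}
In time $2^{O(j)}\mathrm{poly}(N,Q)$ one can construct $\chi_1,\dots,\chi_Q:V\to[j]$ such that $\eta=\avg_i\eta_{\chi_i}$ satisfies $\avg_{|S|=j}\eta(S)^2\le e^{2j}/Q$.
\end{lemma}
\begin{proof}
We have $|\eta_\chi|\le e^j$. So it suffices to choose each $\chi_i$ with $\sum_S\eta_{\chi_i}(S)\sum_{i'<i}\eta_{\chi_{i'}}(S)\le0$. For a uniformly random $\chi_i$ this sum has mean zero. We fix the values of $\chi_i$ one at a time, without increasing the conditional mean.

That mean is a linear combination of expected numbers of $j$-sets on which one given coloring, or each of two, is injective. Each such number is computed in time $4^j\mathrm{poly}(N)$ by a dynamic program that scans $V$ and records the two sets of colors used so far.
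\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coef}]
Construct the colorings of Lemma \ref{lem:color} for each $j\le L+1$, and define
\[
\hat c_k=-\frac{(-1/n)^k}{k}\sum_{\phi\text{ proper},\ \operatorname{rank}\phi<s}\big(1+\eta(V_\phi)\big)W(\phi).
\]

\emph{Error.} By \eqref{eq:walk}, $(\hat c_k-c_k)R^k$ has two parts. The omitted walks contribute a term with second moment at most $\Sigma_s$. The terms containing $\eta$ have second moment at most
\[
(R/n)^{2k}\sum_{\phi,\phi'}\eta(V_\phi)^2\beta(\phi,\phi')\le e^{2k+2}\,\Sigma_0/Q .
\]
The first expression comes from $|ab|\le(a^2+b^2)/2$ and the symmetry of $\beta$. For the inequality, permutation invariance lets us replace $\eta(V_\phi)^2$ by its average over sets of the same size.

By Lemma \ref{lem:count}, a constant $s$ and a polynomial $Q$ make both second moments at most $n^{-3\gamma-1}$. Summing over $k$ and applying Markov's inequality gives the stated accuracy.

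\emph{Run-time.} Group the walks by the isomorphism type $H$ of their image, where isomorphisms preserve sides and multiplicities. If $H$ has $j$ vertices, its contribution to $\hat c_k$ is
\[
\frac{\alpha(H)}{|\mathrm{Aut}\,H|}\cdot\frac{j^j}{j!}\avg_i\mathrm{col}_{\chi_i}(H).
\]
Here $\alpha(H)$ is the coefficient in $c_k$ of the monomial of one copy of $H$. The quantity $\mathrm{col}_\chi(H)$ is the sum of these monomials over all side-preserving maps $\psi:V(H)\to V$ for which $\chi\circ\psi$ is injective. Each ingredient can be computed in time $2^{O(k)}N^{O(s)}$:
\begin{itemize}
\item A type is described by a spanning tree, fewer than $s$ further edges, the multiplicities and the sides. This gives a list of $2^{O(k)}(k+1)^{2s}$ candidates.
\item To compute $\mathrm{col}_\chi(H)$, delete fewer than $s$ vertices of $H$ to leave a forest, and enumerate their images. On the forest, run the dynamic program of \cite{AYZ}, whose state is the image of the current node and the set of colors used.
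\item The same routine counts the isomorphisms from $H$ to another candidate $H'$. Use $H'$ as the target, give its vertices distinct colors, and use the indicators of equal multiplicity as edge weights. This removes duplicates and gives $|\mathrm{Aut}\,H|$.
\item To compute $\alpha(H)$, expand the logarithm of the matching polynomial of $H$, keeping only the monomials that divide the monomial of $H$. There are at most $2^k$ of them.
\end{itemize}
Since $k=O(\ell)$ and $s=O(1)$, the total time is polynomial.
\end{proof}

\section{Approximating permanents with polynomially small mean}

\subsection{Main theorem}

\begin{algorithm}\label{alg}
\emph{Input:} $\mu$ and $A$. \emph{Parameter:} $L=O(\ell)$.
\begin{enumerate}
\item Put $W=A-\mu J$, and compute $\hat c_1,\dots,\hat c_L$ by Proposition \ref{prop:coef}.
\item Put $\hat\Phi=\sum_{k\le L}\hat c_kz^k$, and expand $e^{\hat\Phi}$ to degree $K$.
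\item Output $\mu^n\,n!\ \I[\hat\Phi](1/\mu)$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:main}
Fix $\gamma\ge1$ and let $W$ be a noise matrix. In each case below, with the stated probability and simultaneously for all $\mu$ in the stated range, $\Per(\mu J+W)\ne0$ and Algorithm \ref{alg} computes it to relative error $O(n^{-\gamma})$. The algorithm is deterministic and runs in polynomial time.
\begin{enumerate}
\item[(a)] Fix $q>2$ and $B$, and suppose that all $\E|W_{ij}|^q\le B$. The probability is $1-o(1)$, and for a suitable constant $C$ the range is
\[
|\mu|\ge C\max\Big\{\sqrt{\ln n/n},\ n^{2/q-1}\ln^2n\Big\}.
\]
\item[(b)] Fix $\eps\in(0,1)$, and suppose that $W$ is sub-Gaussian. The probability is $1-O(n^{-\gamma})$, and the range is
\[
|\mu|\ge(1+\eps)\max\Big\{h(W),\ \eps\sqrt{\ln n/n}\Big\}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
In each case we find a constant $\theta<1$ and a radius $R_0\le r/2$ such that $m$ has no root with $|z|\le R_0$, and $1/|\mu|\le\theta^2R_0$. We also check that Proposition \ref{prop:coef} applies with some $R\ge R_0$.

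(a) Apply Lemma \ref{lem:trunc} with $M=n^{2/q}\ell$. At a cost of $O(\ell^{-q})$ in probability, we may assume that $W$ is $M$-bounded. Take $\theta=\frac12$, and let $R_0=R$ be the radius in Proposition \ref{prop:bdd}.

(b) Take
\[
\theta=(1+\eps)^{-1/3},\qquad R_0=\theta/\max\{h(W),\eps\sqrt{\ell/n}\}.
\]
For $|z|\le R_0$ we have $|1+z\Wb_v|\ge1-\theta$ for all $v$. Proposition \ref{prop:sharp}, with parameter $\min\{\eps,1-\theta\}$, shows that w.h.p.\ $m$ has no root in this disk. Lemma \ref{lem:trunc}, with $M=n^{1/4}$ and $q=4\gamma+8$, shows that w.h.p.\ $W$ coincides with an $M$-bounded noise matrix. So Proposition \ref{prop:coef} applies with $R=\eps^{-1}\sqrt{n/\ell}\ge R_0$.

In both cases choose $L=O(\ell)$ with $4r^2\theta^L/(1-\theta)\le n^{-\gamma}$. The first item of Corollary \ref{cor:transfer} and Proposition \ref{prop:coef} give $|\hat\Phi-\ln m|\le2n^{-\gamma}$ on $|z|\le\theta R_0$. The other two items give $g(1/\mu)\ne0$ and
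\[
\I[\hat\Phi](1/\mu)=g(1/\mu)\big(1+O(n^{-\gamma})\big).
\]
Step 1 of the algorithm takes polynomial time by Proposition \ref{prop:coef}. The other steps manipulate polynomials of degree at most $n$.
\end{proof}

\begin{remark}
For $2<q\le4$, the exponent $2/q-1$ in the root bound of (a) cannot be improved. Let each entry be $\pm n^{2/q}$ with probability $1/(2n^2)$ each, and $0$ otherwise. With probability tending to $1/e$, exactly one entry is nonzero. In that case $g(z)=1\pm zn^{2/q-1}$.
\end{remark}

\subsection{Gaussian and Bernoulli matrices}

\begin{corollary}\label{cor:natural}
Fix $\eps>0$ and $\gamma\ge1$. A deterministic polynomial-time algorithm computes $\Per(A)$ to relative error $O(n^{-\gamma})$, with probability $1-o(1)$, in the following cases.
\begin{enumerate}
\item \textbf{Gaussian:} the entries are independent complex Gaussians with variance $1$ and mean $\mu$, where $|\mu|\ge(1+\eps)\sqrt{\ln n/n}$.
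\item \textbf{Bernoulli:} the entries are independent, take values in $\{\pm1\}$ or more generally in $[-1,1]$, and have mean $\mu$, where $|\mu|\ge(1+\eps)\sqrt{2\ln n/n}$.
\end{enumerate}
If the lower bounds on $|\mu|$ are multiplied by $\sqrt{1+\gamma}$, the failure probability is $O(n^{-\gamma})$.
\end{corollary}
\begin{proof}
In the first case, $\Pr(h(W)>x)\le2ne^{-nx^2}$. In the second, Hoeffding's inequality gives $\Pr(h(W)>x)\le4ne^{-nx^2/2}$. Apply Theorem \ref{thm:main}(b) with a smaller $\eps$.
\end{proof}

\subsection{The Gaussian radius is sharp}

\begin{proof}[Proof of Theorem \ref{thm:root}]
Let $\rho_n$ be the smallest modulus of a root of $G(\zeta)=g(\zeta\sqrt{n/\ell})$. We must show that $\rho_n\to1$ in probability. Theorem \ref{thm:main}(b) and the Gaussian bound on $h(W)$ give
\begin{equation}\label{eq:inner}
\Pr(\rho_n\le a)\to0\qquad\text{for every }a<1 .
\end{equation}
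We deduce the other direction from \eqref{eq:inner}.

For each row $i$ let $y_i=\Wb_i\sqrt{n/\ell}$. These variables are i.i.d.\ with density $\frac\ell\pi n^{-|y|^2}$, and they are independent of the centered rows. Let $\xi$ denote all of this data except $y_1$. By linearity in the first row,
\[
G(\zeta)=G_0(\zeta)+y_1\zeta G_1(\zeta),
\]
where $G_0$ and $G_1$ depend only on $\xi$ and equal $1$ at $\zeta=0$. The rational function $f_n=\zeta G_1/G_0$ has $f_n(0)=0$ and $f_n'(0)=1$. Every solution of $f_n(\zeta)=-1/y_1$ is a root of $G$.

Let $\nu$ be the uniform law on a fixed disk or annulus inside $|y|\le a$, where $a<1$. Choose a row $i$ at random and draw $y_i$ from $\nu$ instead. The resulting likelihood ratio is an average of $n$ independent terms, and its variance is $O(n^{a^2-1})$. The variable $\rho_n$ is invariant under row permutations. So drawing $y_1$ from $\nu$ changes the law of $\rho_n$ by $o(1)$ in total variation.

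Suppose that $\Pr(\rho_n>1+\eps)\ge\delta>0$ along a subsequence. Fix a closed annulus $\mathcal A$ inside $\{(1+\eps)^{-1}<|y|<1\}$. By the previous paragraph and Fubini's theorem, the following holds with probability at least $\delta/3$ over $\xi$:
\begin{itemize}
\item[(i)] for at least a fraction $\delta/3$ of all $y\in\mathcal A$, the function $f_n$ omits the value $-1/y$ on $|\zeta|\le1+\eps$.
\end{itemize}
The same reasoning applies to \eqref{eq:inner} for each fixed $a$. By a diagonal argument there are $a_n\to1$ such that, with probability $1-o(1)$ over $\xi$:
\begin{itemize}
\item[(ii)] for all $y$ in the unit disk outside a set of area $o(1)$, the function $f_n$ omits the value $-1/y$ on $|\zeta|\le a_n$.
\end{itemize}
For each large $n$ in the subsequence, fix a $\xi$ with both properties.

By (i), each $f_n$ omits three values on $|\zeta|<1+\eps$ that lie in a fixed compact set and are separated by a constant. By Montel's theorem, a further subsequence converges locally uniformly on this disk, in the spherical metric. The limit $f$ is meromorphic, with $f(0)=0$ and $f'(0)=1$.

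Suppose that $f$ takes a finite value $w$ with $|w|>1$ in the open unit disk. By Hurwitz's theorem, for large $n$ the function $f_n$ takes every value in a fixed neighborhood of $w$ on a fixed compact subset of that disk. This contradicts (ii). So $|f|\le1$ on the unit disk, and the Schwarz lemma gives $f(\zeta)=\zeta$ identically.

The values $-1/y$ with $y\in\mathcal A$ form a compact subset of $|\zeta|<1+\eps$. By Rouch\'e's theorem, $f_n$ takes all of them on that disk once $n$ is large. This contradicts (i).
\end{proof}

\appendix

\section{Mean $n^{-1/2}$ is as hard as mean zero}

We use \cite[Theorem 1.1]{KLb}: for a standard complex Gaussian matrix $W$ and all $x>0$,
\begin{equation}\label{eq:pacc}
\Pr\big(|\Per W|\le x\sqrt{n!}\big)\le Cnx^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $\omega=e^{2\pi i/(n+1)}$ and $A_j=\omega^{-j}W+\mu J$ for $0\le j\le n$. Each $A_j$ is complex Gaussian with mean $\mu$ and variance $1$. The polynomial $y\mapsto\Per(W+yJ)$ has degree $n$, so
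\[
\Per W=\avg_j\Per(W+\omega^j\mu J)=\avg_j\,\omega^{jn}\Per A_j .
\]
Orthogonality of matchings and $n|\mu|^2\le1$ give
\[
\E|\Per A_j|^2=n!\sum_{k=0}^n\frac{n!}{(n-k)!}|\mu|^{2k}\le(n+1)\,n! .
\]
Query the oracle on every $A_j$, with relative error $\eps'$ and failure probability $\delta/(3n+3)$, and form the average above. By Markov's inequality, the additive error is at most $\eps'\sqrt{3(n+1)n!/\delta}$, except with probability $2\delta/3$. By \eqref{eq:pacc}, $|\Per W|\ge\sqrt{\delta\,n!/(3Cn)}$, except with probability $\delta/3$. So $\eps'=\eps\delta/(C'n)$ suffices for a large enough constant $C'$.
\end{proof}

The reduction maps inverse polynomial parameters to inverse polynomial parameters. Corollary \ref{cor:natural} achieves all such parameters when $|\mu|/\sqrt{\ln n/n}\to\infty$. The same guarantee at $|\mu|\le n^{-1/2}$ would therefore extend to $\mu=0$.

\section{Proof of Lemma \ref{lem:saddle}}\label{app:saddle}

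Let $H_0(s)=\ln s-s+1$ and $a_n=n^{n+1}e^{-n}/n!\sim\sqrt{n/2\pi}$. Then $b_k=a_n\int_0^\infty e^{nH_0(s)}s^{-k}\,ds$. If $f$ is the Taylor polynomial of $e^\Phi$ of degree $K$, it follows that
\[
\I[\Phi](z)=a_n\int_0^\infty e^{nH_0(s)}f(z/s)\,ds .
\]
The $k$-th coefficient of $e^\Phi$ has modulus at most $e^{C_0r^2}R^{-k}$.

Put $\rho=(1-\theta)/10$. For complex $s$ with $|s-1|\le3\rho$, we have $|z/s|\le\theta'R$ with $\theta'=\theta/(1-3\rho)<1$. Since $r^2=o(K)$, this gives $|f(z/s)-e^{\Phi(z/s)}|\le e^{-\Omega(K)}$ for such $s$. For every real $s>0$ we have $|f(z/s)|\le e^{o(n)}\max\{1,s^{-K}\}$. Since $K=o(n)$, the real $s$ with $|s-1|>\rho$ contribute $e^{-\Omega(n)}$ to the integral. Hence
\[
\I[\Phi](z)=a_n\int_{1-\rho}^{1+\rho}e^{nH(s)}\,ds+O(e^{-\Omega(K)}),\qquad H(s)=H_0(s)+\Phi(z/s)/n .
\]

Let $\alpha=r^2/n$, which tends to $0$. By Cauchy's estimates, $H-H_0$ and its first two derivatives are $O(\alpha)$ on $|s-1|\le2\rho$. By Rouch\'e's theorem, $H'$ has a zero $s_0=1+O(\alpha)$. At this point $nH(s_0)=O(r^2)$.

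Move the contour to the polygon with vertices $1-\rho$, $s_0-\rho$, $s_0+\rho$, $1+\rho$. On its two short sides $\operatorname{Re}H\le-\Omega(1)$, so they contribute $e^{-\Omega(n)}$. On the long side $H''=-s^{-2}+O(\alpha)$ has real part at most $-\frac12$. Therefore
\[
|e^{nH(s_0+x)}|\le|e^{nH(s_0)}|\,e^{-nx^2/4}\qquad(-\rho\le x\le\rho).
\]
Also $n\big(H(s_0+x/\sqrt n)-H(s_0)\big)\to-x^2/2$, uniformly for bounded $x$. By dominated convergence, the integrals over the long side satisfy
\[
a_n\int e^{nH}\,ds=(1+o(1))\,e^{nH(s_0)},\qquad a_n\int|e^{nH}|\,ds=O\big(|e^{nH(s_0)}|\big).
\]
The first estimate, together with $r^2=o(K)$, gives $|\I[\Phi](z)|\ge\frac12|e^{nH(s_0)}|\ge e^{-O(r^2)}$.

For $\hat\Phi$, make the same reduction to an integral and use the same contour. The integrand changes by a factor $1+O(\delta)$. By the second estimate, the integral changes by $O(\delta)|e^{nH(s_0)}|$. This proves the lemma. \qed

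\end{document}
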